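\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\mf}{mf}
\DeclareMathOperator{\price}{price}
\DeclareMathOperator{\tolled}{tolled}
\DeclareMathOperator{\term}{term}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\blk}{blk}
\DeclareMathOperator{\back}{back}

\title{Predictions Beat Recomputation for Exact Maximum Flow,\\ and All-Pairs Max-Flow Is Truly Subquartic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Van den Brand, Forster, Nazari and Polak used predicted updates to maintain maximum matching size and the number of vertex-disjoint paths faster than by recomputation. Their method is algebraic and does not handle capacities. We show that predictions also beat recomputation for exact maximum flow in directed graphs with polynomially bounded capacities.

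Our algorithm handles $T$ vertex updates, of which $\eta$ are mispredicted, in amortized time $n^{2+o(1)}\bigl(((\eta+1)/T)^{1/60}+n^{-1/200}\bigr)$. Thus every polynomially small error rate gives a polynomial speedup. To our knowledge, no truly subquadratic bound was known even with perfect predictions.

The underlying result is static: $n^{0.3}$ flow instances that share most of a dense network can be solved in $n^{1.995+o(1)}$ time each. In particular, all-pairs maximum flow in directed graphs takes $n^{3.995+o(1)}$ time, and so does all-pairs vertex connectivity. As far as we know, this is the first polynomial improvement on dense graphs over one flow computation per pair, even for unit capacities.
\end{abstract}

\section{Introduction}

A maximum flow in a dense $n$-vertex graph can be computed in $n^{2+o(1)}$ time~\cite{CKLPPS}. A dynamic algorithm that improves on this must answer without reading most of the graph. Van den Brand, Forster, Nazari and Polak~\cite{BFNP} showed that predictions of future vertex updates make this possible for several unweighted problems. They maintain maximum matching size and the number of vertex-disjoint $st$-paths in $O(n^{\omega-1})$ time per accurately predicted update. Their reduction to matrix rank spends one dimension on each unit of flow, so it does not extend to capacities. This leaves the general problem open:

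\begin{center}
\it Can predictions beat recomputation for exact maximum flow?
\end{center}

\paragraph{The Offline Barrier.}
The difficulty is already present with perfect predictions. An update can move the source or the sink, so a positive answer gives a truly subquartic algorithm for \emph{all-pairs} maximum flow. In undirected graphs with edge capacities, Gomory--Hu trees solve that problem in $n^{2+o(1)}$ time~\cite{ALPS}. In dense directed graphs, the best bound we know of is $n^{4+o(1)}$, obtained by treating each pair separately. For combinatorial algorithms this is optimal under the 4-Clique conjecture~\cite{AGI,HLSW}.

\paragraph{Warm-up: Sharing Matrix-Vector Products.}
We use fast matrix multiplication in just one way. Divide $[n]$ into \emph{bands} of $b$ consecutive indices. The \emph{band product} of a matrix $A$ and a set $X\subseteq[n]$ is the table of the sums $\sum_{v\in X\cap J}A[u,v]$, over all rows $u$ and bands $J$.

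\begin{observation}\label{obs:band}
Let $A$ be an $n\times n$ matrix of $O(\log n)$-bit integers. Its band products with $b$ given sets can be computed in total time $\Ot(b\cdot n^2/b^{0.6})$.
\end{observation}
\begin{proof}
This amounts to $O((n/b)^2)$ products of $b\times b$ matrices, and $\omega<2.4$.
\end{proof}

We can therefore run $b$ flow computations side by side, provided that each needs few band products and subquadratic further work. The rest of the paper constructs such a flow algorithm.

\subsection{Our Results}

All input capacities are integers bounded by a polynomial in $n$. All our algorithms are randomized and correct with high probability. Table~\ref{tab} lists the bounds.

\paragraph{Batches of Maximum Flows.}
Let $C$ be an $n\times n$ capacity matrix. An \emph{instance over $C$} is a network on $[n]$ with a source and a sink. Its arcs are those of $C$ inside some set $U\subseteq[n]$, together with at most $n^{3/2}$ extra arcs. The set $U$, the extra arcs and the terminals may differ between instances.

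\begin{theorem}\label{thm:batch}
The exact maximum flow values of $b\le n^{0.3}$ instances over a common matrix can be computed in total time $b^{59/60}\,n^{2+o(1)}$.
\end{theorem}

\paragraph{Fully Dynamic Maximum Flow with Predicted Vertex Updates.}
An update replaces all arcs at one vertex and names a source and a sink. The algorithm must then report the maximum flow value. It can see a queue of $n$ predicted updates. If the actual update is the first one in the queue, that entry is removed and a new prediction is appended. Otherwise the update is a \emph{miss}, and the predictor may rewrite the queue. This includes the queue model of~\cite{BFNP}.

\begin{theorem}\label{thm:dyn}
Any sequence of $T$ vertex updates with $\eta$ misses can be processed in amortized time
\[
n^{2+o(1)}\Bigl(\bigl((\eta+1)/T\bigr)^{1/60}+n^{-1/200}\Bigr).
\]
This includes all preprocessing. The algorithm need not know $T$ or $\eta$.
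\end{theorem}

\paragraph{All-Pairs Maximum Flow.}

\begin{theorem}\label{thm:apmf}
In a directed graph with arc or vertex capacities, the maximum flow values from one source to all sinks can be computed in $n^{2.995+o(1)}$ time. The values for all pairs can be computed in $n^{3.995+o(1)}$ time. The same bounds hold for vertex connectivity.
\end{theorem}

\begin{table}[h]
\centering\small
\caption{Exact maximum flow in dense directed graphs.}\label{tab}
\begin{tabular}{lll}
\toprule
Problem & Using \cite{CKLPPS} & This paper\\
\midrule
Vertex update, miss rate $(\eta+1)/T\le n^{-0.3}$ & $n^{2+o(1)}$ & $n^{1.995+o(1)}$ amortized\\
One source, all sinks & $n^{3+o(1)}$ & $n^{2.995+o(1)}$\\
All pairs & $n^{4+o(1)}$ & $n^{3.995+o(1)}$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Further Discussion}

\paragraph{Consistency, Robustness, and Smoothness.}
Theorem~\ref{thm:dyn} matches our offline bound when misses are rare. It degrades polynomially with the miss rate and never exceeds $n^{2+o(1)}$. Some form of fast matrix multiplication is unavoidable, since any truly subquadratic offline bound gives truly subcubic triangle detection~\cite{AW14}.

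\paragraph{Limitations.}
The saving in the exponent is small, and we have not optimized it. For the unweighted problems of~\cite{BFNP}, that paper is much faster, has worst-case guarantees, and charges less for small displacements in the queue. We report flow values only. Minimum-cost flow remains open.

\subsection{Related Work}

Dynamic algorithms with predictions were introduced in~\cite{BFNP,HSSY,LS}. Henzinger et al.~\cite{HSSY} prove conditional lower bounds for maximum flow with inaccurate predictions. Sensitivity oracles for flows under a few edge changes appear in~\cite{ACP,CKS}. For all-pairs flow with unit capacities, algebraic algorithms are fast when the graph is sparse~\cite{CLL} or only small connectivities are wanted~\cite{AGI,AJ}. We do not use the recent subcubic APSP algorithm of Alman and Vassilevska Williams~\cite{AV26}.

Several of our ideas come from earlier work.
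\begin{itemize}
\item Ordering the vertices by a directed expander hierarchy, so that flows use few long arcs, is due to Bernstein, Blikstad, Saranurak and Tu~\cite{BBST}. Replacing expanders by stars is from the follow-up~\cite{BBLST}. Section~\ref{sec:order} is a dual version of their approach.
\item The optimization method of Section~\ref{sec:toll} follows~\cite{CKLPPS,CKLMP}.
\item Correcting a stale matrix-vector product by brute force is a standard device. Liu~\cite{Liu} relates such products to approximate dynamic matching.
\item The bound on the support of an acyclic flow follows Karger and Levine~\cite{KL}.
\end{itemize}

\subsection{Notation and Tools}

Write $x_+=\max(x,0)$. For an arc $e=(u,v)$ and a vertex potential $y$, let $\nabla_ey=y_v-y_u$. For a network $G$ with capacities $c$, supplies $a\ge0$ and demands $d\ge0$, put
\[
\price_G(y)=\sum_e c_e(\nabla_ey)_+,\qquad \term(y)=\sum_v\bigl(a_vy_v+d_v(1-y_v)\bigr).
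\]
Let $\cut_G(S)=c(S\to \bar S)+a(\bar S)+d(S)$. This is $\price_G+\term$ at the indicator of $\bar S$. The maximum amount of supply that can be routed to demands is $\mf(G)=\min_S\cut_G(S)$.

Numbers have $O(\log n)$ bits. Where we divide, the inverse polynomial rounding error is absorbed by slack in the constants. We use five known results, stated for graphs with $m$ edges.

\begin{enumerate}
\item[(T1)] \emph{Static flows}~\cite{CKLPPS}. Integral maximum flows, minimum-cost flows with optimal potentials, and solutions of feasible systems of difference constraints can be found in $m^{1+o(1)}$ time.
\item[(T2)] \emph{Dynamic trees}~\cite{ST}. In $\Ot(m)$ time we can list the endpoints and multiplicities of a path decomposition of an integral flow. In the same time we can cancel cycles, keeping all net outflows, until the support is acyclic and its unsaturated arcs form a forest.
\item[(T3)] \emph{Cut-matching game}~\cite{KRV}. For an even number $R$ of tokens, a randomized $\Ot(R)$-time player proposes $O(\log^2R)$ bisections. Each is answered by an arbitrary perfect matching across it. With high probability the union of the matchings has edge expansion $\Omega(1)$.
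\item[(T4)] \emph{Directed expander decomposition}~\cite{BPS,SP}. For $\eps\ge1/\mathrm{polylog}(m)$, an unweighted directed multigraph has an ordered vertex partition, computable in $m^{1+o(1)}$ time, with the following properties. At most $\eps m$ edges go from a later part to an earlier one. For each part $Y$ and each $X\subseteq Y$, at least $h\min(|X|,|Y\setminus X|)$ edges go from $X$ to $Y\setminus X$, where $h=m^{-o(1)}$.
\item[(T5)] \emph{Dynamic minimum-ratio cycles} (the solver data structure of~\cite{CKLMP}). There are $\kappa=m^{-o(1)}$ and a deterministic data structure which, for a parameter $\alpha>0$, maintains a circulation $x$, initially zero. Edges have polynomially bounded gradients $\bar g_e$ and lengths $\bar\ell_e>0$, and may carry flow of either sign. We may insert an edge with zero flow, read $x_e$, and change the data of a reported edge. A \emph{step} does one of two things.
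\begin{itemize}
\item It certifies that $\bar g^\top z\ge-\frac1{100}\sum_e\bar\ell_e|z_e|$ for every circulation $z$.
\item It adds to $x$ a circulation $z$ with $\sum_e\bar\ell_e|z_e|\le\alpha$ and $\bar g^\top z=-\kappa\alpha/100$. It then reports some edges, so that every $x_e$ is within $\alpha/\bar\ell_e$ of its value when $e$ was last inserted or reported.
\end{itemize}
Initialization takes $m^{1+o(1)}$ time. The amortized time per operation and the amortized number of reports per step are $m^{o(1)}$.
\end{enumerate}

\section{Technical Overview}

Let $\varphi=b^{-1/60}$. Each instance may spend about $\varphi n^2$ time, so most of its arcs must stay implicit.

\paragraph{Flows with Tolls (Section~\ref{sec:toll}).}
Divide the vertices into about $1/\varphi$ blocks. We can afford to list all arcs inside blocks. For the other arcs we accept a small violation $\theta$ of the dual constraints, which acts as a toll for using them. Coarse approximations of the potentials then suffice to find the arcs that matter, and these approximations change rarely. Band products locate the violated arcs. One run of an incremental optimizer absorbs all of them.

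\paragraph{Removing the Tolls (Section~\ref{sec:order}).}
Subtracting $\theta$ times the block index from each potential cancels the toll on forward arcs, but costs us on backward arcs. We order the blocks so that the capacity of backward arcs is accounted for by a few expanders. A cheap potential is nearly constant on each expander. A random threshold avoids these few values, and then the backward arcs cost almost nothing extra.

\paragraph{Dense Flows (Section~\ref{sec:batch}).}
With general capacities a flow may use $\Omega(n^2)$ arcs. While a capacity class is small relative to the unrouted supply, we replace it by a sample. Later we transfer the flow from the sample to the real arcs. Before doing so we reroute it, so that one number per vertex determines the flow on almost all arcs. Such a flow generalizes from the sample, and its residual network still supports band products.

\paragraph{Parameters.}
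At a constant-factor loss, assume that $b=\varphi^{-60}$ for a power of two $\varphi\ge n^{-1/200}$. We may also assume that $1/\varphi$ exceeds the finitely many $n^{o(1)}$ factors below, since otherwise (T1) already proves Theorem~\ref{thm:batch}. Set
\[
\theta=\varphi^5,\qquad \eps=1/\log^3n,\qquad N=n^{1.6}.
\]
A network on $V=[n]$ is \emph{structured} if it has $\Ot(\varphi n^2)$ listed \emph{explicit} arcs, at most two \emph{implicit} arcs per ordered pair, and supports two operations.
\begin{itemize}
\item A \emph{lookup} returns the implicit arcs of a given pair in $\Ot(1)$ time.
\item A \emph{sweep} takes a set $X$ and an integer $j$, and considers the implicit arcs of capacity at least $2^j$. For every vertex $u$ and band $J$, it returns their total capacity from $u$ to $X\cap J$ and from $X\cap J$ to $u$. We charge $\Ot(\varphi^{33}n^2)$ time for it.
\end{itemize}
Section~\ref{sec:batch} justifies this charge.

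\section{Flows with Tolls}\label{sec:toll}

A \emph{block order} is an ordered partition of $V$ into at most $1/\varphi+1$ blocks of size at most $2\varphi n$. Let $\blk(v)$ be the index of the block of $v$. Fix a structured network $G$, a block order, and a set $P\subseteq V$ with $|P|\ge\varphi n$. Define
\[
\tolled(y)=\sum_{e=(u,v)\in G[P]}c_e\bigl(\nabla_ey-\theta\cdot\mathbf 1[\blk(u)\ne\blk(v)]\bigr)_+ .
\]
Let $M_P$ be $20\varphi n|P|$ plus the number of explicit arcs of $G[P]$.

\begin{lemma}\label{lem:toll}
Let $W$ be a listed network with $\Ot(n)$ arcs on $P$ and at most $n$ new vertices. Let $a,d$ be supported on $P$, each with total at most $\mu$. In $M_Pn^{o(1)}$ time we can compute a potential $y$ with values in $[0,1]$ and a network $H$ such that $H\cup W$ has at most $M_P$ arcs and:
\begin{enumerate}
\item[(a)] $\tolled(y)+\price_W(y)+\term(y)\le\mf(H\cup W)+2\eps\mu$.
\item[(b)] $H$ consists of arcs of $G[P]$ with capacities multiplied by at most $1/\varphi$. The factor is at most $2$ if all implicit arcs have capacity at least $\mu/N$.
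\end{enumerate}
\end{lemma}

We prove the lemma in the next two subsections.

\subsection{The Optimizer}

\paragraph{Initialization.}
Let $2^j$ be the largest power of two not exceeding $\mu/N$. An implicit arc of $G[P]$ is \emph{heavy} if its capacity is at least $2^j$, and \emph{light} otherwise. Initially $H$ contains the explicit arcs of $G[P]$ and a copy of each heavy arc that lies inside a block. We also sample each ordered pair of $P$ with probability $\varphi$, and add its light arcs with capacities divided by $\varphi$.

Later we \emph{insert} heavy arcs, each at most once, whether or not it was copied. We allow at most $n^{1.63}$ insertions and show below that this limit is never reached. This gives (b) and the bound on the number of arcs.

By Hoeffding's inequality, the sample misjudges the light capacity of a fixed cut by more than $\eps\mu$ with probability $\exp(-\Omega(\eps^2\varphi^2N^2/n^2))\le\exp(-n^{1.1})$. With high probability this happens for no cut. Integrating over the threshold cuts of any $y\in[0,1]^P$ gives
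\begin{equation}\label{eq:light}
\price_{\rm light}(y)\le\price_{\rm sample}(y)+\eps\mu .
\end{equation}

\paragraph{A Convex Program.}
Add a root $o$. For each $v\in P$ add an arc $(o,v)$ of capacity $a_v$ and an arc $(v,o)$ of capacity $d_v$, and discard arcs of capacity zero. The arcs $(v,o)$ have cost $w_e=-1$, inserted arcs have $w_e=\theta/4$, and all others have $w_e=0$. There are still at most $M_P$ arcs. Set
\[
\nu=\frac{\eps\mu}{4M_P},\qquad \lambda=\frac{\eps\mu}{4n},\qquad \alpha=\frac{\kappa\nu}{2000}.
\]
Note that $\nu\le\theta^2\lambda$. Choose an inverse polynomial $\xi\le\nu/3$ below all capacities, and let
\[
\beta(x)=\begin{cases}1/x&x\ge\xi,\\(2\xi-x)/\xi^2&x<\xi,\end{cases}
\qquad \rho_e(x)=\max\{\xi,\min(x,c_e-x)\}.
\]
Then $x\beta(x)\le1$, $\beta(x)\ge1/\max(x,\xi)$ and $|\beta'(x)|=1/\max(x,\xi)^2$. The gradient and length of an arc are defined for all real $x$ by
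\[
g_e(x)=w_e+\nu\bigl(\beta(c_e-x)-\beta(x)\bigr),\qquad
\ell_e(x)=\nu/\rho_e(x)+\theta\cdot\mathbf 1[e\text{ was inserted}].
\]
Finally, join $o$ to every other vertex $v$ by a \emph{gauge} edge. Its flow is denoted $x_v$, its gradient is $x_v/\lambda$, and its length is $\theta$. We decrease
\[
\Phi(x)=\sum_e\int_0^{x_e}g_e
\]
over circulations, where the sum includes the gauges. To do so we run (T5) with $\bar g_e=g_e(\bar x_e)$ and $\bar\ell_e=\ell_e(\bar x_e)$, where $\bar x_e$ is the flow when $e$ was last inserted or reported.

\paragraph{Progress.}
Every point $x$ on the segment of a step satisfies $\bar\ell_e|x_e-\bar x_e|\le2\alpha$. On this range $\rho_e$ stays within a factor $1\pm10^{-3}$ of $\rho_e(\bar x_e)$, so $0\le g_e'\le3\bar\ell_e^2/\nu$. The same bound holds for gauges, since $\nu\le\theta^2\lambda$. Hence
\begin{equation}\label{eq:grad}
|g_e(x_e)-\bar g_e|\le 6\alpha\bar\ell_e/\nu=0.003\,\kappa\bar\ell_e .
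\end{equation}
Each step that adds a circulation therefore decreases $\Phi$ by at least $0.007\kappa\alpha$.

Initially $\Phi=0$, and insertions do not change $\Phi$. The term of an arc is minimized in $[0,c_e]$, because $\nu/\xi\ge3$. There it is at least $\min(w_e,0)c_e-O(\nu\log n)$. Thus $\Phi\ge-O(\mu\log n)$. It follows that at most $M_Pn^{o(1)}$ steps add a circulation. Their total \emph{movement}, the sum of $\sum_e\bar\ell_e|z_e|$ over all steps, is at most $\mu n^{o(1)}$. In particular all flows and gradients stay polynomially bounded.

\paragraph{Stationary States.}
Call the state \emph{stationary} when a step returns the certificate. The difference constraints $|\nabla_ey-\bar g_e|\le\bar\ell_e/100$ then have no negative cycle, so they have a solution with $y_o=0$. By~\eqref{eq:grad}, any solution satisfies $|\nabla_ey-g_e(x_e)|\le\ell_e(x_e)/50$. For the gauges this says
\begin{equation}\label{eq:gauge}
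|y_v-x_v/\lambda|\le\theta/50 .
\end{equation}
For an arc we can write $\nabla_ey=w_e'+t_e$ with
\[
\bigl|t_e-\nu(\beta(c_e-x_e)-\beta(x_e))\bigr|\le\nu/(50\rho_e(x_e)).
\]
Here $w'_e\in[0.23\theta,0.27\theta]$ for inserted arcs, and $w'_e=w_e$ otherwise. Since $1/\rho_e(x)\le\beta(x)+\beta(c_e-x)$, we have $-2\nu\beta(x_e)\le t_e\le2\nu\beta(c_e-x_e)$. Together with $\nu/\xi\ge3$, these bounds give
\begin{equation}\label{eq:cases}
\begin{cases}
t_e\le-2&\text{if }x_e<0,\\
(c_e-x_e)t_e\le2\nu\text{ and }-x_et_e\le2\nu&\text{if }0\le x_e\le c_e,\\
t_e\ge2&\text{if }x_e>c_e.
\end{cases}
\end{equation}
In each of the three cases,
\begin{equation}\label{eq:sub}
c_e(t_e)_+\le c_e(t^*)_++x_e(t_e-t^*)+2\nu\qquad\text{for all }t^*\in[-2,2].
\end{equation}
In the middle case this follows from $c_e(t_e)_+-x_et_e\le2\nu$ and $x_et^*\le c_e(t^*)_+$. In the other two it follows from the sign of $t_e-t^*$.

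\paragraph{Insertions.}
To \emph{clip} a number is to project it onto $[0,1]$. Each vertex has a \emph{label}, initially $0$. When the clipped value of $\bar x_v/\lambda$ differs from the label by more than $\theta/50$, we reset the label to the multiple of $\theta/100$ nearest to that value. Between two changes of a label, its gauge accounts for movement $\Omega(\theta^2\lambda)$. So there are at most $n^{1+o(1)}/\theta^2$ label changes in total. Also $|x_v-\bar x_v|/\lambda\le\theta/100$. By~\eqref{eq:gauge}, in a stationary state every label is within $\theta/20$ of the clipped value of $y_v$.

A heavy arc $(u,v)$ is \emph{violated} if it has not been inserted and the label of $v$ exceeds that of $u$ by at least $\theta/2$. Whenever the state is stationary, we insert one violated arc and resume. We stop if there is none.

Suppose we insert $e$ and no label changes before the next stationary state. In that state $\nabla_ey\ge0.4\theta$, so $t_e\ge0.13\theta$. As $c_e\ge\mu/(2N)$, \eqref{eq:cases} gives $x_e\ge c_e-16\nu/\theta\ge c_e/2$. The arc $e$ has then accounted for movement at least $\theta\mu/(4N)$. The number of insertions is therefore at most
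\[
n^{o(1)}(n/\theta^2+N/\theta)\le n^{1.625+o(1)},
\]
which is below the limit.

\paragraph{Output.}
In the final state, compute $y$ by (T1). Let $y^*$ be the $0/1$ potential of a minimum cut of $H\cup W$, with $y_o^*=0$. Sum~\eqref{eq:sub} over all arcs with $t^*=\nabla_ey^*-w'_e$. Since $x$ is a circulation, $\sum_{\text{arcs}}x_e\nabla_e(y-y^*)=\sum_vx_v(y_v^*-y_v)$. By~\eqref{eq:gauge}, each term of the last sum is at most $2|x_v|-x_v^2/\lambda\le\lambda$. Hence
\[
\sum_{\text{arcs}}c_e(\nabla_ey-w'_e)_+\le\mf(H\cup W)+2n\lambda+2\nu M_P=\mf(H\cup W)+\eps\mu .
\]
Now clip $y$, which does not increase the left side. The arcs at the root contribute $\term(y)$, and those of $W$ contribute $\price_W(y)$. The remaining arcs cover $\tolled(y)$ as follows.
\begin{itemize}
\item Explicit arcs and heavy arcs inside blocks occur with $w'_e=0$.
\item Inserted arcs between blocks occur with $w'_e\le\theta$.
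\item Other heavy arcs between blocks are not violated. They have $\nabla_ey\le0.6\theta$ and contribute nothing.
\item Light arcs are covered by~\eqref{eq:light}, at the cost of another $\eps\mu$.
\end{itemize}
This proves (a).

\subsection{Finding Violated Arcs}

Everything so far takes $M_Pn^{o(1)}$ time, except the search for violated arcs. We now implement that search in $\varphi^2n^{2+o(1)}\le M_Pn^{o(1)}$ time.

\paragraph{Snapshots.}
At the start, and after every $\varphi^{12}n$ label changes, take a snapshot of the labels. For each of the $O(1/\theta)$ label values, sweep the set of vertices of $P$ with label at least that value, and the set with label at most that value. Subtract all inserted arcs from the resulting tables, and do the same for each later insertion. There are at most $\varphi^{-22}n^{o(1)}$ snapshots, hence $\varphi^{-27}n^{o(1)}$ sweeps. They cost $\varphi^6n^{2+o(1)}$, including the subtractions.

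Given a vertex $u$, we can now compute, for every band, the capacity of the violated arcs between $u$ and that band. We read the rows of $u$ in the two tables selected by its current label. Then we correct them by lookups for the vertices whose labels changed since the snapshot. This \emph{row computation} takes $\Ot(n/b+\varphi^{12}n)=\Ot(\varphi^{12}n)$ time.

\paragraph{Search.}
Initially all vertices of $P$ are unchecked, and a vertex becomes unchecked again when its label changes. Every violated arc has an unchecked endpoint. We work on one unchecked vertex at a time and keep the list of its bands with a positive total. If the list is empty, the vertex becomes checked. Otherwise we scan one such band in $\Ot(b)$ time, return a violated arc, and subtract its capacity from the total.

We redo the row computation only if the current vertex or some label has changed. This happens at most $n^{1+o(1)}/\theta^2$ times, for a total of $\varphi^2n^{2+o(1)}$. The scans cost $\Ot(n^{1.63}b)\le\varphi^2n^2$. This completes the proof of Lemma~\ref{lem:toll}. \qed

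\section{Removing the Tolls}\label{sec:order}

The goal of this section is to list a subnetwork that carries a constant fraction of the flow.

\begin{theorem}\label{thm:aug}
Let $G$ be structured, let $a(V)=d(V)=\Delta\ge1$, and suppose all implicit arcs have capacity at least $\Delta/N$. In $\varphi n^{2+o(1)}$ time we can list a subnetwork $B$ of $G$ with
\[
3\mf(B)\ge\mf(G)-6\eps\Delta .
\]
\end{theorem}

\subsection{Levels and Stars}

We build levels $1,2,\dots$ in turn. Level $i$ receives a measure $m_i$ on $V$, where $m_1(u)$ is the total capacity leaving $u$. It produces an ordered partition $\mathcal P_i$ of $V$. A part is \emph{big} if it has at least $\varphi n$ vertices, and \emph{small} otherwise. Some big parts $P$ receive a \emph{star}, given by weights $0\le p_i\le m_i$ on $P$. Elsewhere $p_i=0$. Let $\back_i(u)$ be the capacity from $u$ to earlier parts of $\mathcal P_i$. We set
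\begin{equation}\label{eq:measure}
m_{i+1}(u)=\back_i(u)+\bigl(m_i(u)-p_i(u)\bigr)\cdot\mathbf 1[u\text{ lies in a big part of }\mathcal P_i].
\end{equation}
We will have $m_{i+1}(V)\le\frac34m_i(V)$, and we stop when $m_i(V)\le1$. So there are at most $L=O(\log n)$ levels and at most $Q=L/\varphi$ stars.

Let $\sigma=\Theta(1/\log^5n)$ be a power of two. Let $r=O(\log^2n)$ bound the number of rounds in (T3), and let $h=n^{-o(1)}$ be as in (T4). Let $\psi$ be the largest power of two not exceeding $\varphi\sigma h/(4rQ)$, so that $\psi=\varphi^2n^{-o(1)}$.

A star with weights $p$ is represented by a new center vertex, joined to each $v$ in both directions with capacity $\psi p(v)$. Let $B$ consist of all arcs of $G$ that have appeared in a network $H$ returned by Lemma~\ref{lem:toll}, with their true capacities. We maintain that every star satisfies
\begin{equation}\label{eq:star}
\psi\cdot\min_{z\in\mathbb R}\sum_vp(v)|y_v-z|\le\price_B(y)/Q\qquad\text{for all }y\in\mathbb R^V .
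\end{equation}
Thus every $y$ extends to the centers, by weighted medians, so that the stars together have price at most $\price_B(y)$.

An arc $(u,v)$ is \emph{backward} in a block order if $\blk(v)<\blk(u)$.

\begin{lemma}\label{lem:order}
From levels $1,\dots,i-1$ we can compute a block order in $\Ot(n)$ time, such that the backward arcs leaving any $u$ have total capacity at most $m_i(u)+\sum_{k<i}p_k(u)$.
\end{lemma}
\begin{proof}
Sort $V$ lexicographically by $(\mathcal P_{i-1},\dots,\mathcal P_1)$. Let $j(u)$ be the highest level at which $u$ lies in a small part, or $0$ if there is none. If $j(u)>0$, the \emph{group} of $u$ consists of the vertices that share its part at all levels from $j(u)$ upward. Otherwise $u$ is a group by itself. The groups partition the order into intervals of size less than $\varphi n$. Pack consecutive groups greedily into blocks, closing a block once it has $\varphi n$ vertices.

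Put $\back_0=m_1$. We claim that each backward arc $(u,v)$ is counted in $\back_k(u)$ for some $k\ge j(u)$. If $j(u)=0$, take $k=0$. Otherwise $v$ is outside the group of $u$. So the highest level $k$ separating them is at least $j(u)$, and this level puts $v$ before $u$. Finally, unrolling~\eqref{eq:measure} gives
\[
\sum_{k=j(u)}^{i-1}\back_k(u)=m_i(u)+\sum_{k=j(u)+1}^{i-1}p_k(u).\qedhere
\]
\end{proof}

\subsection{Rounding to a Cut}

\begin{lemma}\label{lem:cut}
Suppose levels $1,\dots,i-1$ are built. Let $|P|\ge\varphi n$, and let $W$ be the stars of these levels, restricted to $P$ and the centers. Let $a,d$ be supported on $P$, each with total at most $\mu$, where $\mu\ge\sigma m_i(P)$. In $M_Pn^{o(1)}$ time we can find $H$ as in Lemma~\ref{lem:toll} and a set $S\subseteq P$ with
\[
\cut_{G[P]}(S)\le\mf(H\cup W)+6\eps\mu .
\]
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:toll} with the order of Lemma~\ref{lem:order}. Put $\Theta=2\theta/\varphi=2\varphi^4$ and $D=\eps/(2Q)$. Since $\psi D=\varphi^3n^{-o(1)}$, we have $2\Theta\le\psi D\le D$. Define
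\[
y'_v=y_v-\theta\blk(v)\in[y_v-\Theta,y_v],\qquad S_t=\{v\in P:y'_v<t\},
\]
with $t$ uniform in $[0,1]$. Call $t$ \emph{good} if it is at distance at least $D$ from the $y$-value of every center. This has probability at least $1-\eps$. We bound the expectation of $\cut_{G[P]}(S_t)\cdot\mathbf 1[t\text{ good}]$.

Supplies and demands contribute at most $\term(y)+\Theta\mu$. An arc $e$ is cut with probability at most $(\nabla_ey')_+$. If $e$ is not backward, its contribution is thus at most its term in $\tolled(y)$.

A backward arc $e=(u,v)$ has $\nabla_ey'\le(\nabla_ey-\theta)_++\Theta$. So apart from its term in $\tolled(y)$, it contributes only when $t\in(y'_u,y'_u+\Theta]$. If this interval contains a good $t$, then $y_u$ is at distance at least $D/2$ from all center values. The total star weight on such vertices is at most $2\price_W(y)/(\psi D)$. By Lemma~\ref{lem:order}, the extra contribution of all backward arcs is at most
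\[
\Theta\Bigl(m_i(P)+\frac{2\price_W(y)}{\psi D}\Bigr)\le\Theta\mu/\sigma+\price_W(y).
\]
Since $\Theta(1+1/\sigma)\le\eps$, Lemma~\ref{lem:toll}(a) bounds the expectation by $\mf(H\cup W)+3\eps\mu$.

As $\mf(H\cup W)\le\mu$, the expected cut conditioned on $t$ being good is at most $\mf(H\cup W)+5\eps\mu$. By Markov's inequality, $S_t$ meets the claimed bound with probability $\Omega(\eps)$. We try $O(\eps^{-1}\log n)$ thresholds and keep the best. Each cut is evaluated by one sweep and a scan of the explicit arcs of $G[P]$.
\end{proof}

\subsection{Building a Level}

\begin{lemma}\label{lem:part}
Let $m=m_i$, and let $P$ be big with $m(P)\ge\varphi/100$. In $M_Pn^{o(1)}$ time we can find one of the following:
\begin{enumerate}
\item[(i)] a set $S\subseteq P$ with $m(S),\,m(P\setminus S)\ge\eps m(P)$ and $c(S\to P\setminus S)\le\sigma m(P)$;
\item[(ii)] a star $p\le m$ on $P$ that satisfies~\eqref{eq:star} and has $p(P)\ge m(P)/3$.
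\end{enumerate}
\end{lemma}
\begin{proof}
Let $\gamma$ be the largest power of two not exceeding $\eps m(P)/M_P$. Put $\lfloor m(v)/\gamma\rfloor$ tokens on each $v\in P$, and drop one if their number is odd. The number $R$ of tokens is $\Ot(M_P)$, and $\gamma R\ge0.9\,m(P)$.

Play the game (T3) on the tokens. Each bisection gives two flow problems, one in each direction. In each, a token on one side supplies $\sigma\gamma$ and a token on the other side demands $\sigma\gamma$. The total supply is $\tau=\sigma\gamma R/2$. Apply Lemma~\ref{lem:cut} with $\mu=\sigma m(P)$. Round the capacities of $H\cup W$ down to multiples of $\sigma\gamma$, which loses at most $\eps\mu$ of flow. Then compute a maximum flow in these units.

Suppose its value is below $\tau-8\eps\mu$. Then $\cut_{G[P]}(S)\le\tau-\eps\mu$. Hence $c(S\to P\setminus S)\le\mu$, $a(S)\ge\eps\mu$ and $d(P\setminus S)\ge\eps\mu$. Since $a,d\le\sigma m$, this is outcome (i).

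Otherwise (T2) turns the flow into a directed matching that covers all but $O(\eps R)$ tokens. Call its edges \emph{real}, and complete it to a perfect matching with \emph{fake} edges. The player receives the matching of the first direction.

Suppose the game ends without outcome (i). The union of the matchings of both directions is Eulerian. By (T3), every set of tokens whose size is between $R/4$ and $3R/4$ therefore has $\Omega(R)$ outgoing edges. Only $O(\eps rR)=o(R)$ edges are fake. Apply (T4) to the real edges. Only $o(R)$ of them go from later to earlier parts. So some part $Y$ has at least $R/2$ tokens, as otherwise a suffix of the partition would have size between $R/4$ and $3R/4$. Let $p(v)$ be $\gamma$ times the number of tokens of $Y$ on $v$. Then $p(P)\ge m(P)/3$.

It remains to check~\eqref{eq:star}. Take any $y$ and extend it to the old centers so that $\price_W(y)\le\price_B(y)$. Give each token the value of its vertex, and let $z$ be the median over $Y$. Integrating the expansion of $Y$ over all thresholds gives
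\[
\sum_vp(v)|y_v-z|\le\frac{\gamma}{h}\sum_{e\text{ real}}(\nabla_ey)_+ .
\]
The real edges of one matching are routed in its network $H\cup W$ with $\sigma\gamma$ units each. For that matching, Lemma~\ref{lem:toll}(b) gives
\[
\sigma\gamma\sum_e(\nabla_ey)_+\le\price_H(y)+\price_W(y)\le(2/\varphi)\price_B(y).
\]
There are at most $2r$ matchings, so $\sum_vp(v)|y_v-z|\le\frac{4r}{\varphi\sigma h}\price_B(y)$. By the choice of $\psi$, this is~\eqref{eq:star}.
\end{proof}

\subsection{Putting Everything Together}

\begin{proof}[Proof of Theorem~\ref{thm:aug}]
To build level $i$, start with the single part $V$. Leave a part alone if it is small or has measure below $\varphi m_i(V)/100$. Otherwise apply Lemma~\ref{lem:part}. In outcome (ii), keep the part and its star. In outcome (i), replace $P$ by $(P\setminus S,S)$, in this order, and recurse. One sweep and a scan of the explicit arcs give the contribution of this split to $\back_i$.

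The recursion has depth $O(\eps^{-1}\log n)$. So $\back_i(V)\le O(\sigma\eps^{-1}\log n)\,m_i(V)=o(m_i(V))$. The big parts without a star have total measure at most $m_i(V)/100$. Each star removes a third of the measure of its part. Hence $m_{i+1}(V)\le\frac34m_i(V)$. At each depth the parts are disjoint, so their values $M_P$ sum to $\Ot(\varphi n^2)$. All levels together thus take $\varphi n^{2+o(1)}$ time, which also bounds the size of $B$.

Once $m_i(V)\le1$, apply Lemma~\ref{lem:cut} with $P=V$, $\mu=\Delta$ and the given $a,d$. It shows that $\mf(G)\le\mf(H\cup W)+6\eps\Delta$. In this call the capacities in $H$ are at most twice those in $B$. By~\eqref{eq:star}, every cut of $B$ extends to a cut of $H\cup W$ of at most three times its value. So $\mf(H\cup W)\le3\mf(B)$.
\end{proof}

\section{Batches of Maximum Flows}\label{sec:batch}

We now prove Theorem~\ref{thm:batch}. By binary search, it suffices to decide for each instance whether a given integer amount $F$ can be sent from $s$ to $t$.

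\emph{Class} $j$ consists of the arcs of $C$ inside $U$ with capacity in $[2^j,2^{j+1})$. Its \emph{sample} keeps each arc independently with probability $\varphi$ and divides its capacity by $\varphi$. All samples can be drawn in $\Ot(\varphi n^2)$ time. Every class is at first represented by its sample, and is later \emph{opened}, meaning that the real arcs take over.

\subsection{Opening a Class}

A flow on a class is \emph{tabulated} if it is given as follows. The vertices are partitioned into at most $\varphi^{-3}$ \emph{chunks}. For each vertex $u$ and chunk $Y$, a table declares the arcs of the class from $u$ to $Y$ to be all saturated, all empty, or listed with their flow values. At most $O(\varphi n^2)$ arcs are listed.

\begin{lemma}\label{lem:open}
Let $E_j=2^jn^{1.55}$. With high probability the sample of class $j$ has the following properties.
\begin{enumerate}
\item[(a)] It preserves the capacity of every directed cut of the class up to $\pm E_j$.
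\item[(b)] Given any integral flow on the sample, we can find in $\varphi n^{2+o(1)}$ time an integral tabulated flow on the class, such that the two vectors of net outflows differ by at most $6E_j$ in $\ell_1$-norm.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $K=\varphi^{-2}$ and $\chi(v)=1+(v\bmod K)$. For an integer vector $\pi$, the \emph{sign} of a pair $(u,v)$ is the sign of
\[
\pi_v-\pi_u-\chi(u)\chi(v).
\]
Fix $\pi\in[-nK^2,nK^2]^V$, a sign, and a set $S$, and consider the arcs of the class with that sign that leave $S$. By Hoeffding's inequality, the sample misjudges their capacity by more than $E_j$ with probability $\exp(-\Omega(\varphi^2n^{1.1}))$. There are $n^{O(n)}$ choices, so with high probability this never happens. Taking $\pi=0$ gives (a).

\emph{Rerouting.} Give each sampled arc $(u,v)$ the cost $\chi(u)\chi(v)$. Replace the given flow by a minimum-cost flow with the same net outflows. Let $\pi$ be optimal integer potentials, computed as distances in its residual graph, so that $|\pi_v|\le nK^2$. By complementary slackness, sampled arcs of positive sign are saturated and those of negative sign are empty.

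\emph{Few pairs have sign zero.} Each value of $\chi$ is taken by at most $2n/K$ vertices. Count the triples $(u,u',v)$ in which $(u,v)$ and $(u',v)$ both have sign zero. At most $2n^3/K$ have $\chi(u)=\chi(u')$. In the others, the equation $(\chi(u)-\chi(u'))\chi(v)=\pi_{u'}-\pi_u$ determines $\chi(v)$, so there are at most $2n^3/K$ of these too. By Cauchy--Schwarz, at most $2n^2/\sqrt K=2\varphi n^2$ pairs have sign zero.

\emph{The table.} For each value of $\chi$, sort its vertices by $\pi$ and split them into $1/\varphi$ chunks of size $O(\varphi n/K)$. For fixed $u$, the sign of $(u,v)$ is monotone along this list. Declare $(u,Y)$ saturated if the sign is positive throughout $Y$, empty if it is negative throughout, and listed otherwise. For each $u$ and each value of $\chi$, at most two chunks have mixed signs. So the listed entries cover $O(\varphi n^2)$ pairs, and we can inspect them all.

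\emph{The flow.} Saturate all real arcs of positive sign and leave those of negative sign empty. On these arcs, the net outflow of every set $S$ is within $2E_j$ of its value in the sample. This is an $\ell_1$-error of at most $4E_j$. On the real arcs of sign zero, use (T1) to route as much as possible of the net outflows of the sampled arcs of sign zero. The cuts of these two networks agree up to $E_j$. By the max-flow min-cut theorem at most $E_j$ stays unrouted, which adds at most $2E_j$ to the error.
\end{proof}

\subsection{The Algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:batch}]
For each instance we maintain an integral flow that respects capacities but may violate conservation. The \emph{imbalance} of a vertex is its required net outflow ($F$ at $s$, $-F$ at $t$, and $0$ elsewhere) minus its actual net outflow. Let $a$ and $d$ be the positive and negative parts of the imbalance, and let $\Delta=a(V)=d(V)$.

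\emph{Stages.} We run stages $k=k_0,\dots,0$. Here $k_0=O(\log n)$ is so large that $2^{k_0}$ exceeds $F$ and all capacities. In stage $k$ the network consists of the extra arcs, the classes $j\ge k$, and the samples of the classes $j<k$. The invariant is $\Delta\le2^kN$. We start with the zero flow.

An \emph{augmentation} applies Theorem~\ref{thm:aug} to the residual network $G$ and computes a maximum flow in $B$. If its value is below $\Delta/4$, we answer no. Otherwise we cancel cycles in it by (T2) and add it to the current flow.

In a stage $k\ge1$ we augment while $\Delta>2^kN/10$, and then open class $k-1$ by Lemma~\ref{lem:open}(b). Afterwards $\Delta\le2^kN/10+3E_{k-1}\le2^{k-1}N$, as required. In stage $0$ we augment until $\Delta=0$ and answer yes. There are $O(\log n)$ augmentations in total.

\emph{Correctness.} If we answer yes, we hold a flow of value $F$ in the instance. Conversely, suppose such a flow exists. For every $S$, the quantity $\cut_G(S)-\Delta$ equals the capacity leaving $S$ in the current network minus the required net outflow of $S$. By Lemma~\ref{lem:open}(a),
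\[
\mf(G)\ge\Delta-\sum_{j<k}E_j=(1-o(1))\Delta
\]
whenever we augment. Theorem~\ref{thm:aug} then gives $\mf(B)\ge\Delta/4$, so we never answer no.

\emph{The residual network is structured.} Its implicit arcs come from the opened classes. An arc that the table declares empty is implicit, and so is the reverse of an arc declared saturated. Their capacities are at least $2^k\ge\Delta/N$, as Theorem~\ref{thm:aug} requires. Once an augmentation uses an implicit arc, we record it as an \emph{exception} and store it explicitly from then on.

An augmenting flow is acyclic and has value at most $\Delta$. In a topological order of its support, each of the $n-1$ gaps is crossed by at most $N$ saturated implicit arcs. At most $2n\sqrt N$ of these arcs span at most $\sqrt N$ gaps, and at most $n\sqrt N$ span more. The unsaturated arcs of the support form a forest. So there are $\Ot(n\sqrt N)=\Ot(n^{1.8})$ exceptions overall. Together with the extra arcs, the samples and the listed arcs, this makes $\Ot(\varphi n^2)$ explicit arcs. A lookup consults $C$, the tables and a dictionary of exceptions.

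\emph{Sweeps.} Let $C_j$ be the matrix of entries of $C$ in $[2^j,2^{j+1})$. It is the same for all instances. To sweep a set $X$, consider each opened class $j$ above the sweep's threshold and each of its chunks $Y$.
\begin{itemize}
\item The band product of $C_j$ with $X\cap U\cap Y$ gives the capacity from each $u\in U$ to that set. The table entry $(u,Y)$ says whether it counts as outgoing, as incoming, or not at all.
\item For each of the two states, saturated and empty, take the band product of $C_j^\top$ with the set of $u\in X\cap U$ for which $(u,Y)$ has that state. Its rows in $U\cap Y$ account for the arcs of the class that enter $Y$ from $X$.
\end{itemize}
Finally subtract the exceptions, in $\Ot(n^{1.8})\le\Ot(\varphi^{33}n^2)$ time. A sweep thus needs $O(\varphi^{-3})$ band products with each of $O(\log n)$ shared matrices.

\emph{Running time.} We run each instance until it requests its next sweep, and then serve all requests together. By Observation~\ref{obs:band} and $b^{-0.6}=\varphi^{36}$, such a round takes $\Ot(b\cdot\varphi^{33}n^2)$ time. This is $b$ times the charge for one sweep. Each instance is charged $\varphi n^{2+o(1)}$ in total, which also bounds the number of rounds by $\varphi^{-32}n^{o(1)}$. Building the matrices $C_j$ takes $\Ot(n^2)$ time. The total is $b\varphi n^{2+o(1)}=b^{59/60}n^{2+o(1)}$.
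\end{proof}

\section{Fully Dynamic and All-Pairs Maximum Flow}

\subsection{Vertex Updates with Predictions}

\begin{proof}[Proof of Theorem~\ref{thm:dyn}]
Let $C$ be the current capacity matrix, and let $b\le n^{0.3}$. The graphs produced by the next $b$ predicted updates are instances over $C$. For each of them, $U$ is the set of vertices not yet touched by these updates, and the at most $2bn$ arcs at the other vertices are extra arcs. Theorem~\ref{thm:batch} therefore precomputes the next $b$ answers.

We start with $b=1$. Whenever a batch of answers is used up, we double $b$, up to $n^{0.3}$, and compute the next batch. On a miss we discard the remaining answers, solve the actual instance by (T1), and reset $b=1$.

A maximal run of $\ell$ correctly predicted updates, together with the miss that ends it, costs
\[
n^{2+o(1)}\bigl((\ell+1)^{59/60}+\ell n^{-1/200}\bigr).
\]
There are $\eta+1$ runs, and their values $\ell+1$ sum to $T+1$. By concavity, the total time is $n^{2+o(1)}\bigl((\eta+1)^{1/60}T^{59/60}+Tn^{-1/200}\bigr)$.
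\end{proof}

\subsection{All Pairs}

\begin{proof}[Proof of Theorem~\ref{thm:apmf}]
Each source-sink pair is an instance over the capacity matrix, with no extra arcs. In batches of $n^{0.3}$, Theorem~\ref{thm:batch} spends $n^{1.995+o(1)}$ time per pair.

For vertex capacities, split each $v$ into an arc $(v_{\rm in},v_{\rm out})$ and ask for the flow from $s_{\rm out}$ to $t_{\rm in}$. Giving all arcs of the split graph capacity one counts internally vertex-disjoint paths.
\end{proof}

\end{document}
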